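\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
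\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Bad}{\mathbf{Bad}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\Span}{\mathrm{Span}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\SL}{\mathrm{SL}}
\renewcommand{\setminus}{\smallsetminus}

\begin{document}

\title[Winning criteria for families of weights]{Winning Criteria for Bad Approximability\\ with an Arbitrary Family of Weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
C. Wu proved that the set $\Bad(\br;\bs)$ of weighted badly approximable $m\times n$ matrices is hyperplane absolute winning. We replace the single pair $(\br;\bs)$ by an arbitrary family of weights and heights, each with its own prescribed approximation constant. When the constants are prescribed up to a power, we give a necessary and sufficient condition for the resulting set to be hyperplane absolute winning. When they are prescribed up to a factor, either the set or its complement is Cantor winning, and we determine which. In particular, for a sequence of distinct weights, the matrices whose approximation constants are at least a multiple of $c_1,c_2,\ldots$ form a thick set if and only if $\sum_k c_k<\infty$.
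\end{abstract}

\maketitle

\section{Introduction}

\subsection{Badly approximable matrices for a family of weights}
Fix $m,n\in\NN$ and put $d=m+n$. All logarithms are to base $2$. Let $\cW_a$ be the set of vectors in $\RR^a$ with positive entries of sum $1$, and for $\bw\in\cW_a$ put $\|\bx\|_{\bw}=\max_i|x_i|^{1/w_i}$. The \textsl{approximation constant} of $X\in\RR^{m\times n}$ for the weights $(\br;\bs)\in\cW_m\times\cW_n$ is
\begin{equation}
c(X;\br;\bs):=\inf_{\bp\in\ZZ^m,\ \bq\in\ZZ^n\setminus\{0\}}\|X\bq+\bp\|_{\br}\cdot\|\bq\|_{\bs},
\end{equation}
and $\Bad(\br;\bs)$ is the set where this constant is positive.

Kleinbock and Weiss \cite{KW10} showed that $\Bad(\br;\bs)$ is \textsl{thick}, meaning that it has full Hausdorff dimension in every ball. Kleinbock \cite{Kl98} had asked whether it is winning for Schmidt's game. The answer was known for equal weights \cite{Sch69,BFS13} and for vectors \cite{An16,BNY21} when Wu \cite[Theorem 1.2]{Wu1} proved that $\Bad(\br;\bs)$ is always \textsl{hyperplane absolute winning} (HAW). He then extended this to diagonalizable flows on all homogeneous spaces of finite volume \cite{Wu2}. For submanifolds, see \cite{DS}.

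Countable intersections of HAW sets are HAW. So for any sequence of weights there is a thick set of matrices for which all the constants $c(X;\br_k;\bs_k)$ are positive. This is the matrix form of Schmidt's conjecture, proved for vectors in \cite{BPV,Be}. It gives no lower bound for the constants as $k$ grows, and it does not cover weights that vary with the size of $\bq$. Some loss is to be expected: a $2\times1$ matrix whose constants are bounded below over all weights would contradict Littlewood's conjecture.

\begin{question}\label{Q:main}
How large can the approximation constants be kept, for many weights at once, on a winning set?
\end{question}

To make this precise, call $\tau=(\br;\bs;Q;c)$ a \textsl{test} if $(\br;\bs)\in\cW_m\times\cW_n$, $Q>1$ and $0<c\le1$, and put
\begin{equation}
\delta_X(\tau):=Q\cdot\min\{\|X\bq+\bp\|_{\br}:\ \bp\in\ZZ^m,\ \bq\in\ZZ^n\setminus\{0\},\ \|\bq\|_{\bs}<Q\}.
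\end{equation}
For any family $\cF$ of tests, countable or not, and any $\gamma>0$, let
\begin{equation}
\Bad^\gamma(\cF):=\Big\{X\in\RR^{m\times n}:\inf_{\tau=(\br;\bs;Q;c)\in\cF}c^{-\gamma}\delta_X(\tau)>0\Big\}.
\end{equation}
These sets increase with $\gamma$. We write $\Bad^\infty(\cF)$ for their union and $\Bad^0(\cF)$ for their intersection. For $\cF=\{(\br;\bs;Q;1):Q>1\}$ all of them equal $\Bad(\br;\bs)$.

Our answer is given in terms of volumes. A \textsl{box} is a set
\begin{equation}\label{E:box}
R=\{(\bx,\by)\in\RR^m\times\RR^n:\ |x_i|<\psi_i,\ |y_j|<Q_j\text{ for all }i,j\}.
\end{equation}
We call $\psi_i,Q_j>0$ its \textsl{sides}, and $\lfloor\log(\max_jQ_j/\min_i\psi_i)\rfloor$ its \textsl{level}. A test $\tau$ gives the box
$$
R_\tau^\gamma:=\{(\bx,\by):\|\bx\|_{\br}<c^\gamma/Q,\ \|\by\|_{\bs}<Q\}
$$
of volume $2^dc^\gamma$. For $t\in\NN_0$ set
\begin{equation}
V_\gamma(t):=\vol\Big(\bigcup\{R^\gamma_\tau:\tau\in\cF,\ R_\tau^\gamma\text{ has level }t\}\Big).
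\end{equation}

\begin{theorem}\label{T:main}
For every family $\cF$ of tests, the following are equivalent:
\begin{itemize}
\item[(a)] $\Bad^\infty(\cF)$ is HAW on $\RR^{m\times n}$;
\item[(b)] $\Bad^\infty(\cF)$ is winning;
\item[(c)] the function $V_\gamma$ is bounded for some $\gamma>0$.
\end{itemize}
The same holds for $\Bad^0(\cF)$, with ``some'' replaced by ``every'' in {\rm(c)}.
\end{theorem}

For a single pair of weights every $V_\gamma$ is bounded, so Theorem \ref{T:main} contains Wu's theorem. Our second result locates the critical exponent exactly, using the Cantor potential game of Section \ref{SS:games}.

\begin{theorem}\label{T:critical}
Let $\cF$ be a family of tests, $\gamma>0$, and $mn-\frac12<\alpha<mn$.
\begin{itemize}
\item[(i)] If $V_\gamma$ is bounded, then $\Bad^\gamma(\cF)$ is $\alpha$-Cantor winning. In particular, its intersection with any winning set is thick.
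\item[(ii)] If $V_\gamma$ is unbounded, then the complement of $\Bad^\gamma(\cF)$ is $\alpha$-Cantor winning.
\item[(iii)] If $V_\gamma(t)\to\infty$, then $\dim_H\Bad^\gamma(\cF)\le mn-\frac1{2mn}$.
\end{itemize}
\end{theorem}

Neither theorem assumes any monotonicity or separation, and the weights may approach the boundary of $\cW_m\times\cW_n$. Together they give a sharp quantitative form of Schmidt's conjecture.

\begin{corollary}\label{C:Schmidt}
Let $(\br_k;\bs_k)_{k\in\NN}$ be distinct pairs of weights, let $0<c_k\le1$, and put
$$
S^\gamma:=\Big\{X\in\RR^{m\times n}:\inf_kc_k^{-\gamma}\,c(X;\br_k;\bs_k)>0\Big\}.
$$
\begin{itemize}
\item[(i)] $\bigcup_{\gamma>0}S^\gamma$ is HAW if and only if $\sum_kc_k^\gamma<\infty$ for some $\gamma>0$.
\item[(ii)] $\bigcap_{\gamma>0}S^\gamma$ is HAW if and only if $\sum_kc_k^\gamma<\infty$ for every $\gamma>0$.
\item[(iii)] $S^1$ is thick if and only if $\sum_kc_k<\infty$.
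\end{itemize}
\end{corollary}

At the other extreme, one can use all weights at once. Write $\Pi(\bq)=\prod_j\max\{1,|q_j|\}$.

\begin{corollary}\label{C:all}
Let $\gamma>0$ and $mn-\frac12<\alpha<mn$. The set of $X$ with
$$
\inf_{\bp\in\ZZ^m,\ \bq\in\ZZ^n\setminus\{0\}}\Pi(\bq)\big(\log2\Pi(\bq)\big)^\gamma\prod_{i=1}^m|(X\bq+\bp)_i|>0
$$
is $\alpha$-Cantor winning if and only if $\gamma\ge d-2$.
\end{corollary}

For $(m,n)=(2,1)$, the threshold $\gamma=1$ is the one that Badziahin and Velani \cite{BV} predicted for full dimension. For vectors, full dimension with an additional factor $\log\log$ is due to Badziahin \cite{Ba} and to Fregoli and Kleinbock \cite{FK}.

One part of Question \ref{Q:main} remains open. We do not know whether boundedness of $V_\gamma$ makes $\Bad^\gamma(\cF)$ HAW for that same $\gamma$.

\subsection{Cusp excursions in homogeneous dynamics}
Let $u_X=\left(\begin{smallmatrix}I_m&X\\0&I_n\end{smallmatrix}\right)$, and let $A^+$ be the semigroup of all
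$$
a=\diag(2^{u_1},\ldots,2^{u_m},2^{-v_1},\ldots,2^{-v_n}),\qquad u_i,v_j\ge0,\quad\sum_iu_i=\sum_jv_j.
$$
Put $\lambda(a)=\max_iu_i+\max_jv_j$. For a lattice $\Lambda$, let $\lambda_1(\Lambda)$ be the Euclidean length of its shortest nonzero vector. Then $\Delta(\Lambda)=\max\{0,-\log\lambda_1(\Lambda)\}$ measures its depth in the cusp. Given any function $\varphi:A^+\to[1,\infty]$, consider
\begin{equation}
B(\varphi):=\Big\{X\in\RR^{m\times n}:\sup_{a\in A^+}\frac{\Delta(au_X\ZZ^d)}{\varphi(a)}<\infty\Big\}.
\end{equation}
Let $N_\varphi(t,s)$ be the number of distinct vectors $(\lfloor u_1\rfloor,\ldots,\lfloor v_n\rfloor)$ arising from elements $a$ with $\lfloor\lambda(a)\rfloor=t$ and $\varphi(a)\le s$.

\begin{theorem}\label{T:dyn}
The following are equivalent:
\begin{itemize}
\item[(a)] $B(\varphi)$ is HAW on $\RR^{m\times n}$;
\item[(b)] $B(\varphi)$ is winning;
\item[(c)] there is $C>0$ with $N_\varphi(t,s)\le C^s$ for all $t\in\NN_0$ and $s\in\NN$.
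\end{itemize}
\end{theorem}

If $\varphi=1$ on a set $F\subseteq A^+$ and $\varphi=\infty$ elsewhere, then $B(\varphi)$ consists of the $X$ for which $Fu_X\ZZ^d$ is bounded. For a ray $F$ we recover \cite[Theorem 1.4]{Wu1}. For quasi-rays, thickness was proved by Kleinbock and Neckrasov \cite{KN}.

\subsection{Plan of the paper and ideas of the proofs}
Section \ref{S:pre} collects the facts we need on games, quantitative non-divergence and boxes.

Section \ref{S:nondiv} proves a non-divergence estimate for the subsets of a fractal whose neighborhoods grow slowly in measure. It is uniform over $A^+$, including the walls. The basic step comes from Beresnevich, Nesharim and Yang \cite{BNY21}, in the form given by Wu \cite[Lemma 4.4]{Wu1}: if non-divergence fails on a ball, then one of two nearby diagonal elements produces a much shorter vector. Near a wall we replace this step by the removal of a row or a column. The resulting recursion terminates by itself. So we do not need the global estimate of \cite{Wu1}, whose rate degenerates at the walls.

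Section \ref{S:spectral} treats all the boxes of one level as a single event. We thicken the torus $\{u_X\ZZ^d\}$ inside a closed orbit of a group $\SL_2(\RR)\ltimes N$, along which all these boxes are stable at the same time. The spectral gap of $\SL_2(\RR)$ then applies with no loss in the number of boxes. Thickening and mixing were used to construct bounded orbits by Kleinbock and Margulis \cite{KM96}. Our use of the gap is modeled on estimates for walks on expander graphs, as in \cite{AFWZ}.

Section \ref{S:proofs} builds Alice's strategy from the spectral estimate and deduces all the results above.

\section{Preliminaries}\label{S:pre}

We write $A\ll B$ if $A\le CB$, where $C$ depends only on $m$ and $n$ unless stated otherwise. Balls in $\RR^{m\times n}$ are closed and Euclidean, and $S^{(\rho)}$ is the closed $\rho$-neighborhood of $S$.

\subsection{Three games}\label{SS:games}
In each of the following games Bob chooses nested balls $B_q$ of radii $\rho_q$, for $q\ge0$. Alice wins if $\bigcap_qB_q$ meets the target set, or if Bob cannot move.

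In \textsl{Schmidt's game} \cite{Sch66} with parameters $\alpha,\beta\in(0,1)$, Alice chooses a ball of radius $\alpha\rho_q$ in $B_q$, and Bob chooses $B_{q+1}$ of radius $\alpha\beta\rho_q$ inside it. A set is \textsl{winning} if, for some $\alpha$, Alice can win for all $\beta$.

In the \textsl{hyperplane absolute game} \cite{BFKRW}, Alice removes a neighborhood of an affine hyperplane of radius at most $\beta\rho_q$, and Bob must avoid it with $\rho_{q+1}\ge\beta\rho_q$. A set is \textsl{HAW} if Alice can win for all $\beta\in(0,\frac13)$. HAW sets are winning, and a countable intersection of them is HAW \cite{BFKRW}.

In the \textsl{Cantor potential game} \cite{BH,BHNS} with parameters $\alpha\ge0$ and $\beta\in(0,1)$, one has $\rho_q=\rho_0\beta^q$. After seeing $B_q$, Alice announces, for each $i\ge1$, at most $\beta^{-\alpha i}$ balls of radius $\rho_{q+i}$. The ball $B_{q+1}$ must avoid all announced balls of radius $\rho_{q+1}$. A set is \textsl{$\alpha$-Cantor winning} if Alice can win for all $\beta$.

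The next lemma is proved by a standard potential argument; compare \cite{BHNS}.

\begin{lemma}\label{L:meet}
If $S\subseteq\RR^{m\times n}$ is winning and $S'$ is $\alpha$-Cantor winning with $\alpha<mn$, then $S\cap S'$ is thick.
\end{lemma}
\begin{proof}
Let $\alpha_1$ be a winning parameter for $S$. Fix $\sigma\in(\alpha,mn)$ and a small $\beta$. Starting from any ball, let Bob play the same balls in Schmidt's $(\alpha_1,\beta/\alpha_1)$-game and in the Cantor potential $(\alpha,\beta)$-game, against winning strategies for $S$ and $S'$. Define the weight of $B_q$ to be $\sum(\rho(A)/\rho_q)^\sigma$, summed over the previously announced balls $A$ that meet $B_q$, where $\rho(A)$ is the radius of $A$.

Suppose that this weight is less than $1$. Then all the balls in the sum have radius at most $\rho_{q+1}$. Alice's new balls add at most $\sum_{i\ge1}\beta^{(\sigma-\alpha)i}\le1$ to the sum. Her ball in Schmidt's game contains $N\gg_{\alpha_1}\beta^{-mn}$ candidates for $B_{q+1}$ at mutual distances greater than $2\rho_{q+1}$, and their weights add up to at most $2\beta^{-\sigma}$. So for small $\beta$ at least $N/2$ candidates have weight less than $1$. These are legal in both games. The outcomes of such plays form a Cantor set in $S\cap S'$ of dimension at least $\log(N/2)/\log(1/\beta)$, which tends to $mn$ as $\beta\to0$.
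\end{proof}

We call a nonzero compactly supported Borel measure $\nu$ on $\RR^{m\times n}$ \textsl{admissible} if it is Ahlfors regular and absolutely decaying. That is, there are $\sigma_1,\sigma_2,C>0$ such that
$$
C^{-1}\rho^{\sigma_1}\le\nu(B)\le C\rho^{\sigma_1}\quad\text{and}\quad\nu(B\cap L^{(\epsilon\rho)})\le C\epsilon^{\sigma_2}\nu(B)
$$
for all balls $B$ of small radius $\rho$ centered in $\supp(\nu)$, all affine hyperplanes $L$, and all $\epsilon>0$.

\begin{theorem}[{\cite[Proposition 11]{BNY21}}]\label{T:BNY}
A Borel set that meets the support of every admissible measure is HAW.
\end{theorem}

\subsection{Quantitative non-divergence}
We need the version in which the threshold depends on the rank.

\begin{proposition}\label{P:QND}
Let $\nu$ be admissible. There are $C_0,\alpha_0,r_0>0$ with the following property. Let $B$ be a ball of radius at most $r_0$ centered in $\supp(\nu)$. Let $2\le d'\le d$, let $g:\RR^{m\times n}\to\SL_{d'}(\RR)$ have affine entries, and let $0<\varrho\le1$. Then either
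$$
\nu\{X\in B:\lambda_1(g(X)\ZZ^{d'})<\epsilon\}\le C_0(\epsilon/\varrho)^{\alpha_0}\nu(B)\quad\text{for all }\epsilon>0,
$$
or there are $1\le r<d'$ and a nonzero decomposable $\xi\in\bigwedge^r\ZZ^{d'}$ with $\sup_{X\in B}\|g(X)\xi\|<\varrho^r$.
\end{proposition}

This is \cite[Theorem 2.2]{Kl08} combined with \cite[Proposition 7.3]{KLW}. By the latter, polynomials of degree at most $d$ are absolutely good with respect to $\nu$ on small balls. In particular, their suprema over $B$ and over $B\cap\supp(\nu)$ are comparable.

\subsection{Boxes}\label{SS:boxes}
For $\Omega\subseteq\RR^d$, let
$$
Z(\Omega):=\{X:(X\bq+\bp,\bq)\in\Omega\text{ for some }\bp\in\ZZ^m,\ \bq\in\ZZ^n\setminus\{0\}\}.
$$
The \textsl{type} of the box \eqref{E:box} is the pair $(i,j)$ with $\psi_i$ minimal and $Q_j$ maximal, where ties go to the smallest index. Its \textsl{shape} is the vector of integer parts of the logarithms of its sides. Dividing a minimal $\psi_i$ by $2^e$, with $e\in\NN$, raises the level by exactly $e$.

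Let $\tau$ be a test, and let $r_i$ be a largest entry of $\br$. Then $\psi_i$ is minimal for $R^\gamma_\tau$, and $r_i\ge1/m$. Hence, if $R'$ is obtained from $R_\tau^\gamma$ by dividing $\psi_i$ by $2^e$,
\begin{equation}\label{E:shrink}
X\notin Z(R')\quad\Longrightarrow\quad\delta_X(\tau)\ge2^{-me}c^\gamma.
\end{equation}
In the other direction, for $0<\epsilon\le1$,
\begin{equation}\label{E:dilate}
\delta_X(\tau)\ge\epsilon c^\gamma\quad\Longrightarrow\quad X\notin Z(\epsilon R_\tau^\gamma).
\end{equation}

\begin{lemma}\label{L:corner}
If the boxes $R_k$ have distinct shapes, then $\sum_k\vol(R_k)\ll\vol(\bigcup_kR_k)$.
\end{lemma}
\begin{proof}
Consider the part of $R_k$ in which each coordinate exceeds half of the corresponding side. It has volume $4^{-d}\vol(R_k)$, and a point lies in at most $2^d$ of these parts.
\end{proof}

\section{The Uniform Non-divergence Estimate}\label{S:nondiv}

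In this section $\nu$ is admissible and $K=\supp(\nu)$. All constants may depend on $\nu$.

We need to allow submatrices. A \textsl{parameter} $a$ consists of nonempty sets $I\subseteq\{1,\ldots,m\}$ and $J\subseteq\{1,\ldots,n\}$, together with nonnegative numbers $(u_i)_{i\in I}$ and $(v_j)_{j\in J}$ having the same sum $|a|$. Put $d(a)=|I|+|J|$ and $\lambda(a)=\max u_i+\max v_j$. With $X_{IJ}$ the $I\times J$ submatrix of $X$, let
$$
g_a(X):=\diag\big((2^{u_i})_{i\in I},(2^{-v_j})_{j\in J}\big)\,u_{X_{IJ}},\qquad
E(a,s):=\{X:\lambda_1(g_a(X)\ZZ^{d(a)})<2^{-s}\}.
$$
The sets $E(a,s)$ are open. The elements of $A^+$ are the parameters with $d(a)=d$.

\subsection{Three alternatives}
Put $\eta=1/(12d^2)$.

\begin{lemma}\label{L:step}
There is $s_0\ge2$ such that for every parameter $a$ and every $s\ge s_0$, one of the following holds.
\begin{itemize}
\item[(A)] $E(a,s)=\varnothing$.
\item[(B)] $E(a,s)\subseteq E(a',s/2)$ for some $a'$ with $d(a')=d(a)-1$.
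\item[(C)] There are $a',a''$ with $d(a')=d(a'')=d(a)$ such that each ball $B$ of radius $2^{s/2-\lambda(a)}$ centered in $K$ satisfies
$$
B\subseteq E(a',(1+\eta)s)\cup E(a'',(1+\eta)s)\quad\text{or}\quad\nu(B\cap E(a,s))\ll2^{-\eta\alpha_0s}\nu(2B).
$$
\end{itemize}
In cases {\rm(B)} and {\rm(C)} one has $s<|a|$. Moreover, passing from $a$ to a new parameter does not increase $|a|$ and changes $\lambda(a)$ by at most $s$.
\end{lemma}
\begin{proof}
A nonzero vector $g_a(X)(\bp,\bq)$ of length less than $2^{-s}$ has $\bq\ne0$, and $q_j=0$ whenever $v_j\le s$. So (A) holds if $\max v_j\le s$. From now on assume $\max v_j>s$, so that $|a|>s$.

Suppose that $u_i\le s/2$ for some $i$. Then $|I|\ge2$. Remove $i$ from $I$ and add $u_i$ to another $u_{i'}$. A short vector stays nonzero, because $\bq\neq0$, and its length grows by a factor of at most $2^{s/2}$. This gives (B). If $v_j\le s/2$ for some $j$, then $|J|\ge2$ and short vectors have $q_j=0$. Removing $j$ and adding $v_j$ to another $v_{j'}$ again gives (B).

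Now suppose that all $u_i$ and $v_j$ exceed $s/2$. Put $h=s/4$ and $d'=d(a)$. Choose $i_*,j_*$ with $u_{i_*}$ and $v_{j_*}$ maximal, and let $\be,\bff$ be the corresponding basis vectors of $\RR^{d'}$. Define $a'$ by multiplying the $\bff$-coordinate by $2^h$ and then all coordinates by $2^{-h/d'}$. Define $a''$ by multiplying the $\be$-coordinate by $2^{-h}$ and then all coordinates by $2^{h/d'}$. Each exponent changes by at most $h$, so $a'$ and $a''$ are parameters. All the $u_i$ decrease in $a'$, and all the $v_j$ decrease in $a''$. This proves the last assertion of the lemma in this case.

Let $B$ be as in (C). Since $\lambda(a)>3s/2$, its radius is less than $2^{-s}\le r_0/2$ for large $s_0$. Apply Proposition \ref{P:QND} to $2B$ with $\varrho=2^{-(1-\eta)s}$. The first alternative gives the measure bound in (C). In the second, fix $X\in B$ and put $\zeta=\varrho^{-r}g_a(X)\xi$. Varying the $(i_*,j_*)$-entry of $X$ inside $2B$ gives
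$$
\|\zeta+x\,\be\wedge\iota_{\bff}\zeta\|\le1\quad\text{for }|x|\le2^{2h},
$$
where $\iota_{\bff}$ is contraction by $\bff$. Hence $\|\zeta\|\le1$ and $\|\be\wedge\iota_{\bff}\zeta\|\le2^{-2h}$.

We continue as in \cite[Lemma 4.4]{Wu1}. Let $W$ be the subspace represented by $\zeta$. Then $\|\be\wedge\zeta\|=\dist(\be,W)\|\zeta\|$. Since $\iota_{\bff}\zeta\in\bigwedge^{r-1}W$, we also have $\|\be\wedge\iota_{\bff}\zeta\|\ge\dist(\be,W)\|\iota_{\bff}\zeta\|$. Therefore
$$
\|\be\wedge\zeta\|\cdot\|\iota_{\bff}\zeta\|\le2^{-2h}.
$$
Here $\|\iota_{\bff}\zeta\|$ is the norm of the part of $\zeta$ whose basis wedges contain $\bff$, and $\|\be\wedge\zeta\|$ is the norm of the part whose basis wedges omit $\be$. One of them is at most $2^{-h}$. Accordingly,
$$
\|g_{a'}(X)\xi\|\le2\varrho^r2^{-rh/d'}\qquad\text{or}\qquad\|g_{a''}(X)\xi\|\le2\varrho^r2^{-(d'-r)h/d'}.
$$
By Minkowski's theorem, one of the two lattices has a nonzero vector of length $\ll\varrho\,2^{-h/d^2}=2^{-(1+2\eta)s}$. For large $s_0$ this length is less than $2^{-(1+\eta)s}$, which gives the inclusion in (C).
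\end{proof}

\subsection{Sets with slowly growing neighborhoods}

\begin{proposition}\label{P:robust}
There are $\kappa,\theta\in(0,1)$ with the following property. Let $a$ be a parameter, $S\subseteq K$ a nonempty compact set, and $C_*\ge1$. Suppose that
\begin{equation}\label{E:slow}
\nu(S^{(\rho)})\le C_*\,(2^{\lambda(a)}\rho)^\kappa\,\nu(S)\quad\text{for all }\rho\ge2^{-\lambda(a)}.
\end{equation}
Then $\nu(S\cap E(a,s))\ll C_*2^{-\theta s}\nu(S)$ for all $s\in\RR$.
\end{proposition}
\begin{proof}
We may assume that $\alpha_0\le1$ and $s\ge2^ds_0$. Build a tree with root $(a,s)$ by applying Lemma \ref{L:step} repeatedly. A node has no child in case (A), one child in case (B), and two children in case (C).

Put $\sigma_k=(1+\eta)^ks$, and let $(b,s')$ be a node with $k$ ancestors in case (C). It has fewer than $d$ ancestors in case (B). Hence
$$
2^{-d}\sigma_k\le s'\le\sigma_k,\qquad|\lambda(b)-\lambda(a)|\le(d+\eta^{-1})\sigma_k.
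$$
In particular $s'\ge s_0$, so the lemma applies at every node. A node with children has $s'<|b|\le|a|$, so the tree is finite.

Suppose that $(b,s')$ is in case (C), and put $\rho=2^{s'/2-\lambda(b)}$. Then $2\rho\le2^{L\sigma_k-\lambda(a)}$, where $L=d+\eta^{-1}+1$. Cover $S$ by the balls $B$ of radius $\rho$ centered at a maximal $\rho$-separated subset of $S$. The balls $2B$ lie in $S^{(2\rho)}$ and have bounded overlap. So $\nu(S\cap E(b,s'))$ exceeds the sum of the corresponding quantities for the two children by at most a constant times
$$
2^{-\eta\alpha_0s'}\nu(S^{(2\rho)})\le C_*2^{-(2^{-d}\eta\alpha_0-\kappa L)\sigma_k}\nu(S).
$$
Take $\theta=2^{-d-1}\eta\alpha_0$ and $\kappa=\theta/L$. For each $k$ there are at most $2^k$ such nodes. Summing over the tree gives
$$
\nu(S\cap E(a,s))\ll C_*\nu(S)\sum_{k\ge0}2^k2^{-\theta\sigma_k}\ll C_*2^{-\theta s}\nu(S).\qedhere
$$
\end{proof}

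\subsection{Avoiding the dangerous sets}
We now remove the sets $E(a,s)$ scale by scale and keep track of the measure that survives, in the spirit of Peres and Schlag \cite{PS}.

\begin{proposition}\label{P:point}
There is $\delta>0$ with the following property. If $\cE$ is a countable set of pairs $(a,s)$ such that
$$
\sum_{(a,s)\in\cE,\ \lfloor\lambda(a)\rfloor=t}2^{-\theta s}\le\delta\quad\text{for all }t\in\NN_0,
$$
then some $X\in K$ lies in none of the sets $E(a,s)$, $(a,s)\in\cE$.
\end{proposition}
\begin{proof}
Let $T=\lceil1/\kappa\rceil$ and $\rho_k=2^{-kT}$. Let $Z_k$ be the union of the sets $E(a,s-2)$ over the pairs $(a,s)\in\cE$ with $kT\le\lambda(a)<(k+1)T$. Define compact sets by
$$
S_0=G_0=K,\qquad S_{k+1}=G_k\setminus Z_k,\qquad G_{k+1}=K\cap S_{k+1}^{(\rho_{k+1})}.
$$
We claim that $\nu(G_{k+1})\ge\nu(G_k)/2$ for all $k$.

Assume this for all indices less than $k$. For $j\le k$ we have $G_k\subseteq S_j^{(2\rho_j)}$. By Ahlfors regularity and a covering argument, $\nu(S_j^{(3\rho_j)})\ll\nu(S_j^{(\rho_j)})$. Therefore
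$$
\nu(G_k^{(\rho_j)})\ll\nu(G_j)\le2^{k-j}\nu(G_k).
$$
Together with $\nu(K)\le2^k\nu(G_k)$, this gives $\nu(G_k^{(\rho)})\ll\max\{1,\rho/\rho_k\}^\kappa\nu(G_k)$ for all $\rho>0$. So $G_k$ satisfies \eqref{E:slow} whenever $\lambda(a)\ge kT$, with $C_*$ depending only on $\nu$. Proposition \ref{P:robust} now gives $\nu(G_k\cap Z_k)\ll T\delta\,\nu(G_k)$. This proves the claim if $\delta$ is small.

Choose $X_k\in G_k$, and let $X\in K$ be an accumulation point of this sequence. For each $k$ there is $X'\in S_{k+1}$ with $\|X-X'\|\le2\rho_{k+1}$. If $(a,s)$ is one of the pairs defining $Z_k$, then
$$
\|g_a(X')g_a(X)^{-1}\|\le1+2^{\lambda(a)}\|X-X'\|\le3.
$$
Since $X'\notin E(a,s-2)$, it follows that $X\notin E(a,s)$.
\end{proof}

\begin{corollary}\label{C:point}
There are $\theta_1,\delta_1\in(0,1)$ with the following property. Let $\cR$ be a countable set of boxes with sides $\psi_i\le1\le Q_j$. Suppose that, for each $t$, the sum of $\vol(R)^{\theta_1}$ over the $R\in\cR$ of level $t$ is at most $\delta_1$. Then some $X\in K$ lies in none of the sets $Z(R)$, $R\in\cR$.
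\end{corollary}
\begin{proof}
Let $R\in\cR$ have level $t$, and write $\prod_i\psi_i\prod_jQ_j=2^{-4ds}$. Then $s$ is large if $\delta_1$ is small. Put
$$
I=\{i:\psi_i\le2^{-2s}\},\quad J=\{1,\ldots,n\},\quad u_i=-\log\psi_i-2s,\quad v_j=\log Q_j+2s.
$$
The difference $\sum_Iu_i-\sum_Jv_j$ lies in $[2ds,4ds]$; in particular $I\ne\varnothing$. Add this difference to a largest $v_j$. We obtain a parameter $a$ with $t\le\lambda(a)\le t+1+4ds$. For $X\in Z(R)$, the lattice $g_a(X)\ZZ^{d(a)}$ has a nonzero vector with all coordinates less than $2^{-2s}$ in absolute value. Thus $Z(R)\subseteq E(a,s)$.

Take $\theta_1=\theta/(8d)$. If $\lfloor\lambda(a)\rfloor=t'$, then $2^{-\theta s}\ll\vol(R)^{\theta_1}2^{-\theta_1(t'-t)}$. Summing over $t\le t'$, we see that Proposition \ref{P:point} applies when $\delta_1$ is small.
\end{proof}

\section{The Spectral Estimate}\label{S:spectral}

The objects in this section depend on a type of box. We describe them for the type $(1,1)$. The other types are obtained by permuting rows and columns.

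\subsection{A closed orbit with a spectral gap}
Let $\be_1,\ldots,\be_m,\bff_1,\ldots,\bff_n$ be the standard basis of $\RR^d$, and put
$$
W_-=\Span(\be_2,\ldots,\be_m),\quad W_0=\Span(\be_1,\bff_1),\quad W_+=\Span(\bff_2,\ldots,\bff_n).
$$
With respect to $W_-\oplus W_0\oplus W_+$, let
$$
P=\left\{\begin{pmatrix}I_{m-1}&*&*\\0&h&*\\0&0&I_{n-1}\end{pmatrix}:h\in\SL_2(\RR)\right\}=H\ltimes N,
$$
where $H=\SL(W_0)$ and $N$ is the unipotent radical. Write $H_0=\mathrm{SO}(W_0)$. The group $P$ is unimodular and contains every $u_X$. The orbit $Y_0=P\ZZ^d\cong P/P(\ZZ)$ carries a $P$-invariant probability measure $\mu_0$.

For $t\in\ZZ$ put
$$
g_t=\diag(2^{t/2}I_m,2^{-t/2}I_n),\qquad h_t=\diag(2^{t/2},2^{-t/2})\in H,\qquad z_t=g_th_t^{-1}.
$$
The matrix $z_t$ normalizes $P$ and commutes with $H$. So $Y_t=z_tY_0$ is a $P$-orbit with invariant probability measure $\mu_t=(z_t)_*\mu_0$, and it is isomorphic to $Y_0$ as an $H$-space. It contains all the lattices $g_tu_X\ZZ^d$. Both $z_T$ and $g_T$ carry $\mu_t$ to $\mu_{t+T}$.

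\begin{lemma}\label{L:gap}
Let $T\in\NN$, let $f\in L^2(Y_t)$ be $H_0$-invariant, and put $f_T(\Lambda)=\int_{H_0}f(h_Tk\Lambda)\,dk$. Then
$$
\Big\|f_T-\int f\,d\mu_t\Big\|_2\ll T2^{-T/2}\|f\|_2.
$$
\end{lemma}
\begin{proof}
We may take $t=0$. Let $\mathsf P$ be the projection onto $H_0$-invariant vectors. The operator $\mathsf M=\mathsf Ph_T\mathsf P$ is self-adjoint, since $h_T$ and $h_{-T}$ are conjugate under $H_0$. In a tempered representation its norm is at most the value $\Xi(h_T)\ll T2^{-T/2}$ of the Harish-Chandra function \cite{CHH}.

The group $N$ is generated by the subgroups $\{I+\be_i\bw^\top:\bw\in W_0\}$ and $\{I+\bw\bff_j^\top:\bw\in W_0\}$, where $i,j\ge2$. Each of them generates with $H$ a copy of $\SL_2(\RR)\ltimes\RR^2$. A unitary representation of this group without nonzero $\RR^2$-fixed vectors is tempered on $\SL_2(\RR)$ \cite[Chapter V, Theorem 3.3.1]{HT}. So for each of these subgroups, the orthogonal complement of its fixed vectors in $L^2(Y_0)$ is a tempered representation of $H$. The vectors fixed by all of them form $L^2(\SL_2(\RR)/\SL_2(\ZZ))$. There the complement of the constants is tempered, as the modular surface has no eigenvalue in $(0,\frac14)$ \cite[Chapter 11]{Iw}.

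All these tempered subspaces lie in the spectral subspace of $\mathsf M$ for the interval $[-\Xi(h_T),\Xi(h_T)]$. Their sum is dense in the space of functions of mean zero, and the lemma follows.
\end{proof}

\subsection{The mass of a collection of cubes}
Let $P^-\subseteq P$ be the stabilizer of $\{0\}\times\RR^n$. The map $(p,X)\mapsto pu_X$ is an open embedding of $P^-\times\RR^{m\times n}$ into $P$. Fix a bounded open neighborhood $O^-$ of the identity in $P^-$. The sets $g_TO^-g_{-T}$, $T\ge0$, are uniformly bounded. Fix a bounded open set $O\subseteq P$ that contains all of them and satisfies $H_0O=O$.

For $t\in\NN_0$, let $\cC_t$ be the set of closed dyadic cubes of edge length $2^{-t}$ in $\RR^{m\times n}$. To $D\in\cC_t$ we attach the open, $H_0$-invariant set
$$
\widetilde D:=\{og_tu_X\ZZ^d:o\in O,\ X\in D\}\subseteq Y_t.
$$
The \textsl{mass} of a collection $\cD\subseteq\cC_t$ is $\fm(\cD):=\mu_t(\bigcup_{D\in\cD}\widetilde D)$. It has the following properties.
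\begin{itemize}
\item[(M1)] It is monotone, countably subadditive, and continuous along increasing unions.
\item[(M2)] The masses of single cubes of $\cC_t$ have a positive lower bound depending on $t$.
\item[(M3)] The collection of all subcubes in $\cC_{t+T}$ of the cubes of $\cD\subseteq\cC_t$ has mass $\ll_T\fm(\cD)$.
\end{itemize}
Property (M2) holds because integer translations of $D$ do not change $\widetilde D$. Property (M3) holds because $g_{-T}Og_T$ is covered by finitely many left translates of $O$.

For a function $\phi:\cC_t\to[0,1]$, put $\phi^*=\sup_D\phi(D)1_{\widetilde D}$ and $\|\phi\|_t=\|\phi^*\|_{L^2(\mu_t)}$. Thus $\|1_{\cD}\|_t^2=\fm(\cD)$.

\begin{proposition}\label{P:average}
There is $C_1\ge1$, depending only on $m$ and $n$, with the following property. Let $T\in\NN$ and $\phi:\cC_{t+T}\to[0,1]$. For $D\in\cC_t$, let $\bar\phi(D)$ be the average of $\phi$ over the subcubes of $D$. Then
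$$
\|\bar\phi\|_t\le C_1\big(T2^{-T/2}+\fm(\{\phi>0\})^{1/2}\big)\|\phi\|_{t+T}.
$$
\end{proposition}
\begin{proof}
Put $O_1=H_0O^-\{u_X:X\in[-1,1]^{m\times n}\}O^{-1}$. Let $\Lambda=og_tu_X\ZZ^d\in\widetilde D$, with $o\in O$ and $X\in D$. For $p^-\in O^-$ and $X'\in D$, the element $p=p^-u_{2^t(X'-X)}o^{-1}$ lies in $O_1$, and
$$
g_Tp\Lambda=(g_Tp^-g_{-T})\,g_{t+T}u_{X'}\ZZ^d.
$$
This lattice lies in $\widetilde{D'}$ whenever $X'\in D'\in\cC_{t+T}$. The Haar measure of $P$ is right-invariant, and on bounded subsets of $P^-\times\RR^{m\times n}$ it is comparable to the product measure. Integrating over $p^-$ and $X'$ therefore gives
$$
\bar\phi^*(\Lambda)\ll\int_{O_1}\phi^*(g_Tp\Lambda)\,dp\qquad\text{for all }\Lambda\in Y_t.
$$
The function $f=\phi^*\circ z_T$ on $Y_t$ is $H_0$-invariant. Since $H_0O_1=O_1$, the integral equals $\int_{O_1}f_T(p\Lambda)\,dp$. So $\|\bar\phi\|_t\ll\|f_T\|_2$. Now apply Lemma \ref{L:gap}, together with the Cauchy--Schwarz bound $\int f\,d\mu_t\le\fm(\{\phi>0\})^{1/2}\|f\|_2$.
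\end{proof}

\subsection{Mass and volume}
For an open set $\Omega\subseteq\RR^d$, let $\pi(\Omega)$ be the $\mu_0$-measure of the set of lattices having a vector in $\Omega\setminus W_-$.

\begin{lemma}\label{L:moments}
Let $\Omega$ be a union of boxes.
\begin{itemize}
\item[(i)] If every box has $Q_j\ge1$ for $j\ge2$, then $\pi(\Omega)\ll\vol(\Omega)$.
\item[(ii)] If every box has $\psi_i\le\frac12$ for $i\ge2$ and $\psi_1\le Q_1<2\psi_1$, then $\pi(\Omega)\gg\min\{1,\vol(\Omega)\}$.
\end{itemize}
\end{lemma}
\begin{proof}
A $\mu_0$-random lattice consists of the vectors
$$
\big(\bw_-+M_1\bv,\ h(\bw+M_2\by),\ \by\big),\qquad\bw_-\in\ZZ^{m-1},\quad\bv=(\bw,\by)\in\ZZ^2\times\ZZ^{n-1}.
$$
Here $h$ is Haar distributed in a fundamental domain for $\SL_2(\ZZ)$, the entries of the matrices $M_1,M_2$ are uniform in $[0,1]$, and all of these are independent. Let $F(\bx,\by)$ be the $(m-1)$-dimensional volume of the fiber of $\Omega$ over $(\bx,\by)\in W_0\times W_+$; for $m=1$ this is the indicator of $\Omega$. Put
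$$
\Sigma_{\by}=\int_{W_0}F(\bx,\by)\,d\bx,\qquad\Sigma=\sum_{\by\in\ZZ^{n-1}}\Sigma_{\by}.
$$

For $\bv\ne0$ the vector $M_1\bv$ is uniform modulo $\ZZ^{m-1}$. So averaging over $M_1$ replaces the count over $\bw_-$ by $F(h(\bw+M_2\by),\by)$. For fixed $\by$, the expected sum of this over all $\bw$ with $\bv\ne0$ equals $\Sigma_{\by}$. This follows by averaging over $M_2$ if $\by\ne0$, and from Siegel's formula \cite{Si} if $\by=0$. Hence $\pi(\Omega)\le\Sigma$. Under the hypothesis of (i), the set $\Omega+[-\frac12,\frac12]^{n-1}$, with the cube taken in $W_+$, lies in $2\Omega$. So $\Sigma\le\vol(2\Omega)$, which proves (i).

For (ii), we may assume that the union is finite and that $Q_1=\psi_1$ for each box, at the cost of a bounded factor in the volume. Rounding the $W_+$-coordinates towards zero maps $\Omega$ into itself, so $\Sigma\ge2^{1-n}\vol(\Omega)$. Let $\mathsf N$ count the lattice vectors in $\Omega$ for which $\bv$ is primitive.

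For $\by\ne0$, primitivity depends only on $\bw$ modulo $\gcd(\by)$, and $M_2\by$ is uniform modulo $\gcd(\by)\ZZ^2$. So the restriction to primitive $\bv$ multiplies $\Sigma_{\by}$ by $\prod(1-\ell^{-2})$, over the primes $\ell$ dividing $\gcd(\by)$. For $\by=0$, Siegel's formula for primitive vectors gives the factor $1/\zeta(2)$. Thus $\Sigma/2\le\EE\mathsf N\le\Sigma$.

Each $\bv$ admits at most one $\bw_-$. So $\mathsf N^2$ is at most $2\mathsf N$ plus the number of pairs of lattice vectors in $\Omega$ with $\bv,\bv'$ linearly independent. For such pairs $M_1\bv$ and $M_1\bv'$ are independent modulo $\ZZ^{m-1}$, and averaging over $M_1$ gives the product of two values of $F$. We claim that the independent pairs with given $(\by,\by')$, primitive or not, contribute $\ll\Sigma_{\by}\Sigma_{\by'}$ to the expectation. There are three cases.

\textsl{Case 1: $\by,\by'$ are linearly independent.} Then $M_2\by$ and $M_2\by'$ are independent and uniform modulo $\ZZ^2$, and the contribution is $\Sigma_{\by}\Sigma_{\by'}$.

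\textsl{Case 2: $\by,\by'$ are dependent, but not both zero.} Act on the pair $(\bv,\bv')$ by a matrix in $\SL_2(\ZZ)$ that makes $\by\ne0$ and $\by'=0$. The induced change of variables on $W_0\times W_0$ preserves Lebesgue measure, and linear independence now means $\bw'\ne0$. Average first over $M_2$, and then over $h$ using Siegel's formula. The contribution is again $\Sigma_{\by}\Sigma_{\by'}$, for the original $\by,\by'$.

\textsl{Case 3: $\by=\by'=0$.} The function $F(\cdot,0)$ is a positive combination of indicators of centered squares. Consider two such squares, of areas $\sigma\le\sigma'$. If the larger one contains two independent vectors of $h\ZZ^2$, then it contains $O(\sigma')$ points of this lattice. By Siegel's formula for the smaller square, the expected number of independent pairs is $O(\sigma\sigma')$. The claim follows by bilinearity.

Therefore $\EE\mathsf N^2\ll\Sigma+\Sigma^2$, and $\pi(\Omega)\ge(\EE\mathsf N)^2/\EE\mathsf N^2\gg\min\{1,\Sigma\}$.
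\end{proof}

\begin{proposition}\label{P:mass}
Let $\Omega$ be a union of boxes of type $(1,1)$ and level $t\ge0$.
\begin{itemize}
\item[(i)] If all the sides $Q_j$ are at least $1$, then the cubes of $\cC_t$ that meet $Z(\Omega)$ have mass $\ll\vol(\Omega)$.
\item[(ii)] For each $\epsilon>0$ there is $M=M(\epsilon,m,n)$ with the following property. If all the sides $\psi_i$ are at most $1$ and $\vol(\Omega)\ge M$, then the cubes of $\cC_t$ not contained in $Z(\Omega)$ have mass at most $\epsilon$.
\end{itemize}
\end{proposition}
\begin{proof}
Let $R$ be one of the boxes. In $g_tR$, the sides along $\be_1$ and $\bff_1$ agree up to a factor $2$. The sides along $W_-$ are at least the side along $\be_1$, and the sides along $W_+$ are at most the side along $\bff_1$. Since $P$ is block upper triangular, for each compact $P'\subseteq P$ there is $L\ge2$, depending only on $P'$, with
\begin{equation}\label{E:stable}
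P'g_t\Omega\subseteq Lg_t\Omega.
\end{equation}
Note also that $P$ preserves $W_-$, and that $g_tu_{X'}=u_{2^t(X'-X)}g_tu_X$.

If $D$ meets $Z(\Omega)$, then by \eqref{E:stable} every lattice in $\widetilde D$ has a vector in $Lg_t\Omega\setminus W_-$, with $L\ll1$. Applying $z_t^{-1}$, we see that the mass in (i) is at most $\pi(Lh_t\Omega)$. Lemma \ref{L:moments}(i) proves (i).

For (ii), let $U$ be the union of the sets $\widetilde D$ over the cubes in question. Fix $T\in\NN$ and put $U'=H_0h_{-T}U$. Every lattice in $U'$ has the form $pg_tu_X\ZZ^d$, with $X\notin Z(\Omega)$ and with $p$ in a compact set depending only on $T$. Since $\psi_i\le1$, the lattice $u_X\ZZ^d$ has no nonzero vector in $\Omega$. By \eqref{E:stable}, there is $L=L(T)\ge2$ such that no lattice in $U'$ has a nonzero vector in $L^{-1}g_t\Omega$. If $\vol(\Omega)\ge L^d$, then Lemma \ref{L:moments}(ii) gives
$$
1-\mu_t(U')\ge\pi(L^{-1}h_t\Omega)\gg1,
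$$
with a constant independent of $T$. For $f=1_U$, the function $f_T$ vanishes outside $U'$. So Lemma \ref{L:gap} gives $\mu_t(U)^2\ll T^22^{-T}\mu_t(U)$. It remains to choose $T$ large.
\end{proof}

\section{Proofs of Theorems \ref{T:main}, \ref{T:critical} and \ref{T:dyn}}\label{S:proofs}

Throughout this section $mn-\frac12<\alpha<mn$. There is one mass for each of the $mn$ types.

\subsection{A strategy against cubes of small mass}

\begin{proposition}\label{P:strategy}
Given $\beta\in(0,1)$ and $\rho_0>0$, there is $\delta>0$ with the following property. Suppose that for each type and each $t\in\NN_0$ we are given a collection $\cD_t\subseteq\cC_t$ whose mass for that type is at most $\delta$. Then, in the Cantor potential $(\alpha,\beta)$-game with initial radius $\rho_0$, Alice can keep the outcome outside all of these cubes.
\end{proposition}
\begin{proof}
Fix $\omega\in(mn-\alpha,\frac12)$. Let $T$ be a large integer, and choose $k_0\ge0$ with $2^{-k_0T}\le\rho_0$.

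We first work with one type. For $k>k_0$, let $\cE_k\subseteq\cC_{kT}$ consist of all subcubes of the cubes in $\cD_t$ with $(k-1)T<t\le kT$. Define $\cE_{k_0}$ in the same way, using all $t\le k_0T$. By (M1) and (M3), given $\delta'>0$ we can choose $\delta$ so that $\fm(\cE_k)\le\delta'$ for all $k\ge k_0$.

For $l\ge k_0$, define $\cG_k^l\subseteq\cC_{kT}$ by downward induction on $k$. It is empty for $k>l$. For $k_0\le k\le l$, it consists of $\cE_k$ together with all cubes in which the proportion of subcubes belonging to $\cG^l_{k+1}$ exceeds $2^{-\omega T}$. If $\fm(\cG^l_{k+1})\le2\delta'$, then Proposition \ref{P:average} gives
$$
\fm(\cG_k^l)\le\delta'+2^{2\omega T}C_1^2\big(T2^{-T/2}+\sqrt{2\delta'}\big)^2\cdot2\delta'.
$$
Since $\omega<\frac12$, this is at most $2\delta'$ if $T$ is large and $\delta'$ is small in terms of $T$.

The collections $\cG^l_k$ increase with $l$. By (M1), their union $\cG_k$ has mass at most $2\delta'$. By (M2), we may choose $\delta'$ so small that $\cG_{k_0}=\varnothing$. Moreover $\cE_k\subseteq\cG_k$, and a cube of $\cC_{kT}\setminus\cG_k$ has at most $2^{(mn-\omega)T}$ subcubes in $\cG_{k+1}$.

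For $k\ge k_0$, let $q_k$ be the first index with $\rho_{q_k}\le2^{-kT}$. Then $\rho_{q_k}>\beta2^{-kT}$. Alice will ensure that $B_{q_k}$ meets no cube of $\cG_k$, for any type. This holds for $k=k_0$. Suppose that it holds for $k$. The ball $B_{q_k}$ meets at most $4^{mn}$ cubes of $\cC_{kT}$. So the cubes of $\cG_{k+1}$, of all types, that meet it can be covered by $O_\beta(2^{(mn-\omega)T})$ balls of radius $\rho_{q_{k+1}}$. Alice may announce up to
$$
\beta^{-\alpha(q_{k+1}-q_k)}\ge(\beta2^T)^\alpha
$$
balls of this radius. As $mn-\omega<\alpha$, this is enough if $T$ is large in terms of $\alpha$, $\omega$ and $\beta$. She announces the cover, and the induction continues.
\end{proof}

\begin{definition}
A set $S\subseteq\RR^{m\times n}$ is \textsl{thin} if, for every $M$, there is a union $\Omega$ of boxes of one level $t\ge0$, with all sides $\psi_i\le1$, such that $\vol(\Omega)\ge M$ and $S\cap Z(\Omega)=\varnothing$.
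\end{definition}

\begin{corollary}\label{C:thin}
The complement of a countable union of thin sets is $\alpha$-Cantor winning. In particular, such a union is not winning.
\end{corollary}
\begin{proof}
Let $S_1,S_2,\ldots$ be thin. Given $\beta$ and Bob's first ball, take $\delta$ from Proposition \ref{P:strategy}. In the definition of a thin set we may require all the boxes to have the same type, since this costs at most a factor $mn$ in volume. By Proposition \ref{P:mass}(ii), $S_k$ is then covered by a collection of cubes of one size whose mass, for some type, is at most $2^{-k}\delta$. By (M1), Proposition \ref{P:strategy} applies to all these collections together. The last assertion follows from Lemma \ref{L:meet}.
\end{proof}

\subsection{Proof of Theorem \ref{T:critical}}
For $0<\epsilon\le1$, let $S_{\gamma,\epsilon}$ be the set of $X$ with $\delta_X(\tau)\ge\epsilon c^\gamma$ for all $\tau\in\cF$. It is closed and invariant under integer translations, and $\Bad^\gamma(\cF)=\bigcup_{k\in\NN}S_{\gamma,1/k}$.

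(i) Given $\beta$ and Bob's first ball, take $\delta$ from Proposition \ref{P:strategy}. In each box $R_\tau^\gamma$, of type $(i,j)$ say, divide $\psi_i$ by $2^e$. This preserves types and raises all levels by $e$. So the union $\Omega$ of the new boxes of a given type and level $t$ has volume at most $2^{-e}\sup V_\gamma$. By Proposition \ref{P:mass}(i), if $e$ is large, the cubes of $\cC_t$ that meet $Z(\Omega)$ have mass at most $\delta$, for every type and every $t$. Alice avoids all these cubes, and by \eqref{E:shrink} the outcome lies in $\Bad^\gamma(\cF)$. The second statement is Lemma \ref{L:meet}.

(ii) Dilation does not change the level of a box. So if $V_\gamma$ is unbounded, then every $S_{\gamma,\epsilon}$ is thin by \eqref{E:dilate}. Now apply Corollary \ref{C:thin}.

(iii) Fix $\epsilon$ and $T\in\NN$, and let $D_0=[0,1]^{m\times n}$. By \eqref{E:dilate} and Proposition \ref{P:mass}(ii), there is $k_1$ such that for each $k>k_1$ the cubes of $\cC_{kT}$ meeting $S_{\gamma,\epsilon}$ have mass at most $2^{-T}$ for some type. Given $l>k_1$, fix a type that serves at least $(l-k_1)/(mn)$ of the indices $k_1<k\le l$.

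Let $\phi_l$ be the indicator of the cubes of $\cC_{lT}$ that meet $S_{\gamma,\epsilon}$, and define $\phi_{k-1}=\bar\phi_k$ on $\cC_{(k-1)T}$ for $1\le k\le l$. Each $\phi_k$ vanishes on the cubes that miss $S_{\gamma,\epsilon}$. By Proposition \ref{P:average}, passing from $\phi_k$ to $\phi_{k-1}$ multiplies the norm by at most $2C_1T$. At the indices served by our type, it multiplies the norm by at most $2C_1T2^{-T/2}$. With (M2) we obtain
$$
\phi_0(D_0)\ll(2C_1T)^l\,2^{-T(l-k_1)/(2mn)}.
$$
The set $S_{\gamma,\epsilon}\cap D_0$ is covered by $2^{mnlT}\phi_0(D_0)$ cubes of $\cC_{lT}$. Letting $l\to\infty$ gives
$$
\dim_HS_{\gamma,\epsilon}\le mn-\frac1{2mn}+\frac{\log(2C_1T)}T.
$$
Finally let $T\to\infty$. \qed

\subsection{Proof of Theorem \ref{T:main}}
Let $\nu$ be admissible, and take $\theta_1,\delta_1$ from Corollary \ref{C:point}. We claim that
\begin{equation}\label{E:claim}
V_\gamma\text{ is bounded and }\gamma'\ge2\gamma/\theta_1\quad\Longrightarrow\quad\supp(\nu)\cap\Bad^{\gamma'}(\cF)\ne\varnothing.
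\end{equation}
In the proof of this claim, constants may depend on $\cF$, $\gamma$ and $\gamma'$.

Let $\widehat R_\tau$ be obtained from $R_\tau^{\gamma'}$ by rounding each side up to a power of $2$. It still has $\psi_i\le1\le Q_j$. Fix $k\in\NN_0$, and consider the tests with $2^{-k-1}<c^\gamma\le2^{-k}$. By Lemma \ref{L:corner}, their boxes $R_\tau^\gamma$ of any given level have $O(2^k)$ shapes. The logarithms of the sides of $R_\tau^\gamma$ and $\widehat R_\tau$ differ by $O(k+1)$, and hence so do their levels. So these tests give $O(2^k(k+1)^{d+1})$ distinct boxes $\widehat R_\tau$ of any given level. Each of them satisfies $\vol(\widehat R_\tau)^{\theta_1}\ll c^{\gamma'\theta_1}\le2^{-2k}$. Summing over $k$, we see that the sum of $\vol^{\theta_1}$ over the distinct boxes $\widehat R_\tau$ of level $t$ is bounded uniformly in $t$.

For each $\tau$, choose $i$ with $r_i$ maximal and divide the side $\psi_i$ of $\widehat R_\tau$ by $2^e$. This side is minimal among the $\psi$'s, so the level rises by exactly $e$. Each of the distinct rounded boxes produces at most $m$ new ones. For large $e$, the new boxes therefore satisfy the hypothesis of Corollary \ref{C:point}. Together with \eqref{E:shrink}, this proves \eqref{E:claim}.

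The sets $\Bad^\gamma(\cF)$ and $\Bad^\infty(\cF)$ are Borel. If some $V_\gamma$ is bounded, then \eqref{E:claim} and Theorem \ref{T:BNY} show that $\Bad^\infty(\cF)$ is HAW, and hence winning. If no $V_\gamma$ is bounded, then $\Bad^\infty(\cF)=\bigcup_{j,k\in\NN}S_{j,1/k}$ is a countable union of thin sets. By Corollary \ref{C:thin} it is not winning.

Now suppose that every $V_\gamma$ is bounded. Given $\gamma'$ and $\nu$, apply \eqref{E:claim} with $\gamma=\theta_1\gamma'/2$. This shows that every $\Bad^{\gamma'}(\cF)$ is HAW, and hence so is $\Bad^0(\cF)=\bigcap_k\Bad^{1/k}(\cF)$. If some $V_\gamma$ is unbounded, then $\Bad^\gamma(\cF)$ is not winning, and neither is its subset $\Bad^0(\cF)$. \qed

\subsection{Proof of Theorem \ref{T:dyn}}
The set $B(\varphi)$ is the union over $\gamma\in\NN$ of the closed sets
$$
S_\gamma=\{X:\Delta(au_X\ZZ^d)\le\gamma\varphi(a)\text{ for all }a\in A^+\}.
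$$

Assume (c), and let $\nu$ be admissible. For each $t\in\NN_0$, each $s\in\NN$, and each vector counted by $N_\varphi(t,s)$, choose one element $a$ giving rise to it, and form the pair $(a,\gamma s)$. For large $\gamma$ we have $\sum_{s\ge1}C^s2^{-\theta\gamma s}\le\delta$. So Proposition \ref{P:point} gives $X\in\supp(\nu)$ outside all the sets $E(a,\gamma s)$.

Let $a'\in A^+$ have $\varphi(a')<\infty$, and put $s=\lceil\varphi(a')\rceil$. The entries of $a'$ agree up to a factor $2$ with those of an element $a$ from a chosen pair $(a,\gamma s)$. Hence
$$
\Delta(a'u_X\ZZ^d)\le\gamma s+1\le(2\gamma+1)\varphi(a').
$$
Thus $X\in B(\varphi)$, and Theorem \ref{T:BNY} gives (a). Clearly (a) implies (b).

Assume that (c) fails. Then $N_\varphi(t,s)2^{-d\gamma s}$ is unbounded for every $\gamma$. Let $\Omega$ be the union of the boxes $d^{-1}2^{-\gamma s}a^{-1}(-1,1)^d$ over all $a$ with $\lfloor\lambda(a)\rfloor=t$ and $\varphi(a)\le s$. These boxes have level $t$ and sides $\psi_i\le1$, and $S_\gamma\cap Z(\Omega)=\varnothing$. By Lemma \ref{L:corner}, $\vol(\Omega)\gg N_\varphi(t,s)2^{-d\gamma s}$. So every $S_\gamma$ is thin, and (b) fails by Corollary \ref{C:thin}. \qed

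\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{C:Schmidt}]
We have $S^\gamma=\Bad^\gamma(\cF)$ for $\cF=\{(\br_k;\bs_k;Q;c_k):k\in\NN,\ Q>1\}$. Let $\ell_k\ge1/d$ be the sum of the largest entry of $\br_k$ and the largest entry of $\bs_k$. For fixed $k$, the values of $\log Q$ that give level $t$ lie in an interval of length $1/\ell_k\le d$. The corresponding boxes therefore lie in one box of volume $\ll c_k^\gamma$. Hence
$$
\sup_tV_\gamma(t)\ll\sum_kc_k^\gamma.
$$

Conversely, for fixed $k$ and large $t$ there is such a box of level $t$. The logarithms of its sides form the vector $t(-\br_k,\bs_k)/\ell_k+O_{k,\gamma}(1)$. The vectors $(-\br_k,\bs_k)/\ell_k$ are distinct. So, for two different values of $k$, the volume of the intersection of the boxes tends to $0$ as $t\to\infty$. Hence
$$
\liminf_{t\to\infty}V_\gamma(t)\ge2^d\sum_kc_k^\gamma.
$$
Thus $V_\gamma$ is bounded if the series converges, and tends to infinity otherwise. Now apply Theorems \ref{T:main} and \ref{T:critical}.
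\end{proof}

\begin{proof}[Proof of Corollary \ref{C:all}]
Let $\cF$ consist of all tests with $c=1/\log(2Q)$. We have $\inf_{\bs}\|\bq\|_{\bs}=\Pi(\bq)$ for nonzero integer $\bq$, and $\inf_{\br}\|\bx\|_{\br}=\prod_i|x_i|$ when all $|x_i|\le\frac12$. So the set in the corollary is $\Bad^\gamma(\cF)$. In the rest of the proof $t$ is large, and constants may depend on $\gamma$.

A box $R_\tau^\gamma$ of level $t$ has $\log Q\asymp t$ and volume $\asymp t^{-\gamma}$. The logarithms of its sides are $O(t)$. For a fixed type, the level and the volume determine two independent linear combinations of these logarithms up to $O(1)$. So $O(t^{d-2})$ shapes occur at level $t$. On the other hand, every pair of weights occurs at level $t$, and the shape determines the weights up to $O(1/t)$. So $\gg t^{d-2}$ shapes occur. With Lemma \ref{L:corner} we obtain $V_\gamma(t)\asymp t^{d-2-\gamma}$.

If $\gamma\ge d-2$, then Theorem \ref{T:critical}(i) applies. If $\gamma<d-2$, then the set is not thick by Theorem \ref{T:critical}(iii), so it is not $\alpha$-Cantor winning by Lemma \ref{L:meet}.
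\end{proof}

\end{document}
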